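\documentclass[a4paper,pre]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{First-order transitions in strongly bond-diluted Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quenched bond-diluted $q$-state Potts model on the hypercubic lattice has a first-order transition for every $q\ge3$, as soon as the mean number $2d(1-p)$ of bonds per site exceeds a constant depending only on $q$. In high dimensions $d$ the first-order line therefore reaches bond concentrations within a constant factor of the percolation threshold. The same holds in each dimension $d\ge3$ for bonds of longer, finite range, and the method also covers couplings of both signs. The transition temperature and the latent heat are determined asymptotically. The proof patches together domains taken from independent samples of the disorder. It needs neither reflection positivity nor a symmetry between the coexisting phases.
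\end{abstract}

\maketitle

\section{Introduction}

Series expansions and Monte Carlo (MC) simulations supply most of what is known about the effect of quenched bond disorder on first-order transitions above two dimensions. Hellmund and Janke~\cite{hj} derived star-graph series for bond-diluted $q$-state Potts models with the dilution $p$ and the dimension $d$ as symbolic parameters. For $d=3$, $q=4$ they found signals of a softening to a continuous transition at finite $p$. As they point out, a high-temperature series cannot locate a first-order transition, because it continues into the metastable region. Which part of the $(p,d)$ plane is first order has to be decided by other means.

In two dimensions disorder removes the latent heat~\cite{aw}; see Ref.~\cite{susun} for the length scale on which this happens. For $d\ge3$ one expects the latent heat to survive up to a tricritical disorder strength~\cite{iw,cj}. Numerical work in three dimensions supports this picture~\cite{balles,chat,merc,fern}.

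For pure models, first-order transitions have been proved at large $q$~\cite{ks}, and for every $q\ge3$ in high dimensions~\cite{bc} or with interactions of long range~\cite{bcc,gm}. These proofs rely on reflection positivity or on translation-invariant contour expansions, and quenched dilution destroys both. The rigorous methods for random fields~\cite{bk,dz} and their recent generalization~\cite{chen} treat weak disorder and phases related by a symmetry. An approach to weak impurities without symmetry was outlined by Zahradn\'{\i}k~\cite{zah}. We know of no earlier proof of a latent heat for a strongly diluted Potts model on $\mathbb Z^d$.

Here we show that the nearest-neighbor model has a first-order transition whenever
\begin{equation}\label{eq:main}
 2d(1-p)\ge C(q),\qquad q\ge3 .
\end{equation}
In high dimensions almost all bonds may thus be removed. The condition is optimal up to the value of the constant, since there is no transition for $2d(1-p)<1$. We obtain the corresponding statement in three dimensions, including $q=4$, for bonds of longer range. The nearest-neighbor model in $d=3$ is not covered.

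Several of our tools are borrowed. The multiscale treatment of disorder fluctuations goes back to Fisher, Fr\"ohlich and Spencer~\cite{ffs}, and its application to differences of free energies to Ding and Zhuang~\cite{dz}. Entropy inequalities of Shearer's type~\cite{shearer} and sparse descriptions of contours are familiar from high-dimensional Peierls arguments~\cite{gk,ps}. The derivation of mean-field bounds from a short description of the local fields follows Refs.~\cite{cd,bm}. The new step is to build each pure phase from domains of many independent samples. This replaces the missing symmetry between order and disorder.

Section~\ref{sec:m} defines the model and states the theorem. In Sect.~\ref{sec:c} we construct the contours and bound their entropy. Section~\ref{sec:a} contains the patching argument and its consequences for the phase diagram.

\section{Model}
\label{sec:m}

We work on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $N=L^d$ sites, where $L$ is a power of two. Sites $x,y$ share a bond if $|x-y|_1$ is odd and at most $\ell$. This lattice is bipartite, and we call its coordination number $z$. Two cases are treated together:
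\begin{itemize}
\item[(I)] the hypercubic lattice, $\ell=1$ and $z=2d$, with arbitrary $d\ge3$;
\item[(II)] a fixed dimension $d\ge3$, with arbitrary range $\ell$.
\end{itemize}
Each spin $\sigma_x$ is one of the $q$ unit vectors of $\mathbb R^q$, and
\begin{equation}
 Z(K)=\sum_\sigma\exp\Big(\sum_{\langle xy\rangle}K_{xy}\,\sigma_x\cdot\sigma_y\Big),\qquad K_{xy}=\beta J_{xy}.
\end{equation}
The $J_{xy}$ are independent and identically distributed, and $[\ldots]$ denotes their average. We assume $[J]>0$ and $|J|\le z[J]$, and put
\begin{equation}
 b=\beta z[J],\qquad \eps=\frac{[J^2]}{z[J]^2}\ge\frac1z .
\end{equation}
Then $|K|\le b$, $[K]=b/z$ and $[K^2]=b^2\eps/z$. For bond dilution, $J=0$ with probability $p$ and $J=J_0$ otherwise, so $1/\eps=z(1-p)$ is the mean number of bonds per site. Let $f_L(b)=N^{-1}[\ln Z]$. It is standard that $f_L$ converges to a convex function $f$, and that $N^{-1}\ln Z\to f$ in probability.

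Mean-field theory maximizes
\begin{equation}
 \phi_b(m)=S(m)+\tfrac b2|m|^2,\qquad S(m)=-\sum_a m(a)\ln m(a),
\end{equation}
over probability vectors $m$. Denote the maximum by $\phi^*(b)$. At
\begin{equation}
 b_c=\frac{2(q-1)}{q-2}\ln(q-1)
\end{equation}
there are exactly $q+1$ maximizers~\cite{ew}, which we call wells. The well $m_0$ is uniform. For $k\ge1$, the well $m_k$ has $k$th component $(q-1)/q$ and all other components $1/(q(q-1))$.

\begin{theorem}
Let $q\ge3$ be an integer and $\eta>0$. There is $\eps_0>0$, depending only on $q$, $\eta$ and, in case (II), on $d$, such that the following holds for $\eps\le\eps_0$.

(a) There is a point $b_t$ with $|b_t-b_c|\le\eta$ at which
\begin{equation}
 \Big|f'(b_t-)-\frac1{2q}\Big|\le\eta,\qquad
 \Big|f'(b_t+)-f'(b_t-)-\frac{(q-2)^2}{2q(q-1)}\Big|\le\eta .
\end{equation}

(b) For all large $L$ there is $b_L$ with $|b_L-b_c|\le\eta$ at which the phases coexist. Under the disorder-averaged Gibbs measure, $N^{-1}\sum_x\sigma_x$ lies within $\eta$ of $m_0$ with probability at least $1/2-\eta$, and within $\eta$ of each other well with probability at least $1/(2q)-\eta$.
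\end{theorem}

We need a few more mean-field facts. Put $T_b(u)(a)=e^{bu(a)}/\sum_{a'}e^{bu(a')}$, $T=T_{b_c}$ and $W=\phi^*(b_c)-\phi_{b_c}\ge0$. The wells are fixed points of $T$. The Jacobian $b_c(\mathrm{diag}\,m-mm^{\mathsf T})$ is symmetric, and at a well its eigenvalues are among $0$, $b_c/q$ and $b_c/(q(q-1))$. We have $b_c<q$, because $2\ln t<t-1/t$ for $t=q-1>1$. Hence there are $\theta<1$ and $\zeta>0$ with
\begin{equation}\label{eq:contr}
 |T(u)-m_k|\le\theta|u-m_k|\qquad\text{if }|u-m_k|\le\zeta .
\end{equation}
We take $\zeta$ so small that the wells are more than $2\zeta$ apart and $\zeta<|m_1|-|m_0|$. Throughout, $b_c/2\le b\le2b_c$. The functions $\ln$, $S$ and $W$ will only be evaluated at vectors with components at least $e^{-2b_c}/q$, where they are smooth.

\section{Contour generation}
\label{sec:c}

The proof follows this recipe:
\begin{itemize}
\item Tune $b$ so that half of the sites are locally disordered.
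\item Describe the large domain walls with an entropy much smaller than their area.
\item For each phase, cover the lattice with domains of that phase taken from independent samples.
\item Compare free energies, and conclude that large walls are too rare to mix the phases.
\end{itemize}

\subsection{Basic notations and inequalities}

The symbols $\E$ and $\Pb$ refer to the joint law of couplings, spins and auxiliary random variables. Unspecified sites $x,y$ under $\E$ or $\Pb$ are a uniformly chosen site and a uniformly chosen neighbor. We write $\E[F;A]=\E[F\ind_A]$, and $H$ is the Shannon entropy. Auxiliary variables are independent of $(K,\sigma)$, and all entropies are conditional on them. The bounds below are concave, so they can be averaged over these variables.

A small parameter $\delta>0$ is fixed first. Constants $C_0$ depend only on $q$ and, in case (II), on $d$. Constants $c,C>0$ may also depend on $\delta$. The notation $o(\cdot)$ refers to $\eps\to0$, which forces $z\to\infty$, and is uniform in $L\ge L_0(d,\ell)$.

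Let $(Dg)_x$ be the average of a field $g$ over the neighbors of $x$, and set
\begin{equation}
 u=D\sigma,\qquad \pi_x=T_b(u_x).
\end{equation}

\begin{lemma}\label{l:ent}
Let $\cL$ take finitely many values $l$, and suppose $\E e^{F_l}\le1$ for each fixed $l$. Then $\E F_{\cL}\le H(\cL)$.
\end{lemma}
\begin{proof}
With $p_l=\Pb(\cL=l)$ we have $\E[p_{\cL}e^{F_{\cL}}]\le\sum_lp_l\E e^{F_l}\le1$. Apply Jensen's inequality.
\end{proof}

\begin{lemma}\label{l:av}
For coefficients $c_e\in[-1,1]$ on the bonds, which may depend on $\sigma$,
\begin{equation}\label{eq:av}
 \Big|\ln\E\Big[\exp\sum_ec_e\big(K_e-\tfrac bz\big)\,\Big|\,\sigma\Big]\Big|\le\frac{C_0\eps}{z}\sum_e|c_e| .
\end{equation}
After averaging over the disorder, the law of $\sigma_x$ given all other spins is within $C_0\eps$ of $\pi_x$.
\end{lemma}
\begin{proof}
Condition on $\sigma$ and on all couplings except $K_e$. The law of $K_e$ is then tilted by a factor $e^{\psi(K_e)}$ with $|\psi(K)|\le|K|$, since $0\le\partial\ln Z/\partial K_e\le1$. The conditional mean of $e^{c_eK_e}$ is
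\[
 1+\frac{[(e^{c_eK}-1)e^{\psi}]}{[e^\psi]}=1+c_e[K]+O\big(|c_e|[K^2]\big).
\]
Integrating the couplings one at a time gives Eq.~(\ref{eq:av}). For two configurations, $\Pb(\sigma')/\Pb(\sigma)=\E[\exp\sum_ec_eK_e\,|\,\sigma]$ with $c_{xy}=\sigma'_x\cdot\sigma'_y-\sigma_x\cdot\sigma_y$. Changing a single spin gives the second claim.
\end{proof}

The next lemma allows mean-field replacements on any random set of small entropy.

\begin{lemma}\label{l:loc}
Let $H(\cL)\le hN$. Suppose $\cL$ determines probability vectors $\rho_x$ and weights $c_{xy}\in[-1,1]$, and put $\mu=\E|c_{xy}|$. Then
\begin{equation}\label{eq:loc}
 \big|\E\,c_{xy}(zK_{xy}\sigma_x\cdot\sigma_y-b\rho_x\cdot\rho_y)\big|
 \le C_0\Big(\eps\mu+\sqrt{\mu h}+h+\E|c_{xy}|\big(|\pi_x-\rho_x|+|\pi_y-\rho_y|\big)\Big).
\end{equation}
The same holds with $\sigma_y,\pi_y,\rho_y$ all replaced by one fixed probability vector. If $\cL$ determines vectors $a_x$ with $|a_x|\le1$ and $\mu=\E|a_x|$, then
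\begin{equation}\label{eq:site}
 |\E\,a_x\cdot(\sigma_x-\pi_x)|\le C_0\big(\eps\mu+\sqrt{\mu h}+h\big).
\end{equation}
\end{lemma}
\begin{proof}
Fix the value of $\cL$ appearing in the coefficients, and condition on the odd spins. These determine $\pi_x$ at the even sites. Reveal the even spins one at a time. By Lemma~\ref{l:av}, for $|\lambda|\le1$ the exponential of
\[
 \sum_{x\ \rm even}\big\{\lambda a_x\cdot(\sigma_x-\pi_x)-C_0(|\lambda|\eps+\lambda^2)|a_x|\big\}
\]
has mean at most one. Lemma~\ref{l:ent} and optimization over $\lambda$ bound the even part of Eq.~(\ref{eq:site}), even if the $a_x$ also depend on the odd spins. The odd part is treated alike.

For Eq.~(\ref{eq:loc}), first replace $zK_{xy}$ by $b$. By Eq.~(\ref{eq:av}) and Lemma~\ref{l:ent} this costs $C_0(\eps\mu+h)$. Next replace the even spin of each bond by $\pi$, using the bound just proved, and then by $\rho$. Finally do the same for the odd spin.
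\end{proof}

\subsection{Choice of the temperature}

\begin{lemma}\label{l:mf}
Uniformly in $b$, we have $\phi^*(b)\le f_L(b)\le\phi^*(b)+o(1)$ and
\[
 \E\big[\phi^*(b)-\phi_b(\pi_x)+|\pi_x-\pi_y|^2+|\pi_x-u_x|^2\big]=o(1).
\]
\end{lemma}
\begin{proof}
The lower bound on $f_L$ is the Gibbs variational principle for a product measure. Let $\xi_x\in\{0,1\}$ be independent auxiliary variables of mean $z^{-1/2}$, and let $\cL$ record the spins with $\xi_x=1$. Then $H(\cL)=o(N)$. The estimate $\hat u=z^{1/2}D(\xi\sigma)$ obeys $\E|\hat u_x-u_x|^2\le z^{-1/2}$. Put $\rho=T_b(\Pi\hat u)$, where $\Pi$ projects onto the probability vectors, so that $\E|\rho_x-\pi_x|=o(1)$. We have
\begin{equation}\label{eq:id}
 f_L=N^{-1}H(\sigma|K)+\tfrac z2\E K_{xy}\sigma_x\cdot\sigma_y
\end{equation}
and $H(\sigma|K)\le H(\cL)-N\E\,\sigma_x\cdot\ln\rho_x$. Lemma~\ref{l:loc} now gives
\[
 f_L\le\E\big[\phi_b(\pi_x)-\tfrac b4|\pi_x-\pi_y|^2\big]+o(1).
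\]
This proves everything except the bound on $\pi-u$. For that, Lemma~\ref{l:av} gives $\E|D(\sigma-\pi)_x|^2\le C_0\eps$, and $\E|(D\pi)_x-\pi_x|^2\le\E|\pi_x-\pi_y|^2$.
\end{proof}

Note that $\phi_b=\phi_{b_c}+\frac12(b-b_c)|m|^2$ and that $|m|$ is smallest at $m_0$. For $b<b_c$ the only maximizer is therefore $m_0$, while for $b>b_c$ all maximizers have $|m|\ge|m_1|$. By Lemma~\ref{l:mf} and continuity in $b$, there is $b_L=b_c+o(1)$ with $\Pb(|u_x-m_0|\le\zeta)=1/2$. \emph{From now on $b=b_L$.} Lemma~\ref{l:mf} and color symmetry give:
\begin{equation}\label{eq:half}
 \parbox{0.8\textwidth}{With probability $1-o(1)$, the vectors $u_x,\pi_x,\pi_y$ are within $o(1)$ of the same well. This well is $m_0$ with probability $\frac12+o(1)$, and $m_k$ with probability $\frac1{2q}+o(1)$ for each $k\ge1$.}
\end{equation}

Call $x$ a \emph{defect} if $|\pi_x-T((D\pi)_x)|>\delta^2$.

\begin{lemma}\label{l:def}
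The expected number of defects in any random set $V\subset\Lambda$ is at most $Ce^{-cz}\E|V|+CH(V)$.
\end{lemma}
\begin{proof}
Since $T_b-T=o(1)$, a defect has $|D(\sigma-\pi)_x|>c$. Consider even sites and condition on the even spins. Generate the odd spins successively from independent uniform variables $U_y$, by inverting their conditional distribution functions. Let $\sigma^*_y$ be the spin that $U_y$ would produce from $\pi_y$. By Lemma~\ref{l:av}, $\sigma_y=\sigma_y^*$ unless $U_y$ falls into a set of measure at most $C_0\eps$ that depends only on $\pi_y$. Let $\chi_y$ indicate this event.

A defect at $x$ implies the event $|D(\sigma^*-\pi)_x|+2(D\chi)_x>c$. By Hoeffding's inequality this event has probability at most $e^{-2c'z}$ for some $c'>0$. Each $U_y$ enters $z$ of these events. Finner's inequality~\cite{finner} states that $\E\prod g_x\le\prod(\E g_x^z)^{1/z}$ if the $g_x\ge0$ are functions of independent variables and each variable enters at most $z$ of them. For fixed $V$, the number $n_V$ of even defects in $V$ thus obeys $\E e^{c'n_V}\le(1+e^{-c'z})^{|V|/z}$. Apply Lemma~\ref{l:ent}, and repeat for the odd sites.
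\end{proof}

\subsection{Contours and their erasure}

We round $\pi$ to a field $v$ with finitely many values. If $|\pi_x-m_k|\le\delta$, set $v_x=m_k$. Otherwise let $v_x$ be a point within $\delta^2$ of $\pi_x$, chosen by a fixed rule from a finite set of vectors farther than $\delta$ from all wells.

For any field, a bond is \emph{broken} unless both ends carry the same well. A site is \emph{irregular} if it lies on a broken bond. Distance means $|x-y|_1/\ell$, so a ball of bounded radius has at most $z^{C_0}$ sites. Bonds with $|x-y|_1=1$ are called unit edges.

For the fields $v,\bar v,w$ of this subsection, bonds of any one direction are broken with probability at most $C_0$ times the average over directions. In case (I) this holds by symmetry. In case (II), write a bond vector as $e=e_1+e_2+e_3$, where $e_1,e_2$ are independent and uniform among the odd vectors within $\ell^1$-distance $\ell/4$ of $e/3$. Each $e_i$ is a bond vector and takes any value with probability at most $C_0/z$. If the original bond is broken, so is one of these three.

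Suppose $x$ is not a defect and fewer than $\delta^2z$ of its neighbors have $v\ne m_k$. Then Eq.~(\ref{eq:contr}) gives $|\pi_x-m_k|\le\theta(\delta+2\delta^2)+\delta^2\le\delta$. Hence
\begin{equation}\label{eq:rigid}
 \ind[v_x\ne m_k]\le\delta^{-2}\big(D\ind[v\ne m_k]\big)_x+\ind[x\text{ is a defect}] .
\end{equation}
Let $Y$ be the displacement of a six-step random walk along the bonds. Set $\bar v_x=m_k$ if $v_{x+Y}\ne m_k$ has $Y$-probability at most $\delta^{12}/2$. If there is no such $k$, set $\bar v_x=v_x$.

\begin{lemma}\label{l:thick}
(a) $\ind[\bar v_x\ne v_x]\le C\sum_{i=0}^5(D^i\ind[\text{defect}])_x$.

(b) If $x$ is irregular for $\bar v$, at least $cdz^2$ bonds within distance $20$ of $x$ are broken for $v$.
\end{lemma}
\begin{proof}
Part (a) follows by iterating Eq.~(\ref{eq:rigid}) six times. For (b), let $M$ be the number of such bonds. Fix a bond vector $e$ and a site $x'$ within distance $7$ of $x$. The bond from $x'+Y$ to $x'+Y+e$ is broken with $Y$-probability at most $C_0M/(dz^2)$. In case (I) this holds because $Y$ takes any value with probability at most $15z^{-3}$. In case (II) use the bound $1/z$ for $Y$ together with the decomposition of $e$ above.

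Let $y$ be $x$ or one of its neighbors, and let $Y'$ be an independent copy of $Y$. Following the two walks, we find that
\[
 v_{x+Y}=v_{y+Y}=v_{y+Y+Y'}=v_{y+Y'}
\]
is a well, except with probability $C_0M/(dz^2)$. If $M<cdz^2$ with $c$ small, $v_{y+Y}$ therefore equals one fixed well with probability at least $1-\delta^{12}/2$, and this well is the same for all $y$. So $x$ is regular for $\bar v$.
\end{proof}

Take all sites within distance $20$ of the irregular sites of $\bar v$. The components of this set, connected through unit edges, are the \emph{contours}. Their diameters are measured in the maximum norm, in lattice units.

The difference of $\bar v$ along a unit edge vanishes unless both ends are irregular, and all irregular corners of a plaquette lie in one contour. The differences belonging to a single contour $\gamma$ thus sum to zero around every plaquette. If $\mathrm{diam}\,\gamma<L/4$, they are the differences of a function $F_\gamma$ supported in the smallest box $Q_\gamma$ containing the irregular sites of $\gamma$. This function is constant on every other contour. It vanishes on other contours of diameter at least $\mathrm{diam}\,\gamma$, since these do not fit into $Q_\gamma$.

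For $n=1,2,4,\ldots,L/4$ we erase the small contours by putting
\begin{equation}
 w^{[n]}=\bar v-\sum_{\mathrm{diam}\,\gamma<n}F_\gamma .
\end{equation}
Let $\Gamma$ be the union of the remaining contours. On $\Gamma$ we have $w^{[n]}=\bar v$. Elsewhere $w^{[n]}$ is locally constant and takes well values, inherited from the boundary of $\Gamma$. (If all contours are erased, evaluate it at a site of a largest contour $\gamma$ outside $Q_\gamma$.) The broken bonds of $w^{[n]}$ are exactly those of $\bar v$ in $\Gamma$. Let $s_n$ be the probability that a bond is broken for $w^{[n]}$.

If $w^{[n]}_x\ne w^{[2n]}_x$, one of the $2n$ unit edges following $x$ in the first lattice direction is broken for $w^{[n]}$. Also $w^{[1]}=\bar v$, and $\Pb(\bar v_x\ne v_x)=o(1)$ by Lemmas~\ref{l:def} and \ref{l:thick}(a). Therefore
\begin{equation}\label{eq:mis}
 \Pb\big(w^{[n]}_x\ne v_x\big)\le o(1)+C_0\sum_{n'<n}n's_{n'},
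\end{equation}
where $n'$ runs over powers of two. The theorem will follow from the next bound.

\begin{proposition}
For small $\delta$, sufficiently small $\eps$ and large $L$, we have $s_n\le z^{-1}n^{-5/4}$ for all $n=1,2,4,\ldots,L/4$.
\end{proposition}

Suppose this fails, and let $n$ be the first value at which it does. Write $w=w^{[n]}$ and $s=s_n$, and let $I$ be the set of irregular sites of $w$. Thus $sN\le\E|I|\le zsN$. By Eqs.~(\ref{eq:half}) and (\ref{eq:mis}),
\begin{equation}\label{eq:small}
 \Pb(w_x\ne v_x)=o(1),\qquad s=o(1),\qquad s>z^{-1}n^{-5/4}.
\end{equation}
Since $d\ge3$, the last inequality shows that $N^{-1/2}\ln^2N/s\to0$ as $L\to\infty$, so finite-size terms of this order can be dropped. The density $s$ may be extremely small, and every error below must be small \emph{relative to $s$}. The contradiction is reached in Sect.~\ref{sec:cmp}.

\subsection{Entropy and energy of the large contours}

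\begin{lemma}\label{l:code}
Let $\Xi$ be a random subset of $I$ whose points carry marks from a fixed finite set. If $\E|\Xi|\le M$, then
\[
 H(\Xi)\le CdM\ln\big(2+z^{C}sN/M\big)+\ln(N+1).
\]
\end{lemma}
\begin{proof}
Join the points of the grid $(n\mathbb Z)^d$ by a tree of at most $Nn^{1-d}\le zsN$ unit edges. Attach each contour in $\Gamma$, which has at least $n$ sites, by a path of at most $dn$ unit edges. The resulting connected set can be toured from the origin by a walk of length $t$ with $\E t\le z^CsN$.

Encode $|\Xi|$, the marks, and the displacements $\Delta$ between consecutive points of $\Xi$ in order of first visit. A code with weights proportional to $\prod_i(1+|\Delta_i|)^{-2}$ costs at most $Cd\ln(2+|\Delta|_1)$ per displacement, and $\sum|\Delta|_1\le t$. The claim follows because $M\ln(2+t/M)$ is jointly concave and increasing in both variables.
\end{proof}

Choose a maximal subset $X\subset I$ with mutual distances greater than $40$. Then $\Gamma$ lies within distance $60$ of $X$, and $\E|X|\ge z^{-C}sN$. Lemma~\ref{l:code} gives $H(X)\le Cd\ln z\,\E|X|$. By Lemma~\ref{l:def}, the same bound holds for the expected number of defects within distance $70$ of $X$. By Lemma~\ref{l:thick}(a), it also holds for the expected number of sites of $\Gamma$ with $w\ne v$.

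The balls of radius $20$ around $X$ are disjoint and lie in $\Gamma$. Counting the bonds in them that are broken for $v$, Lemma~\ref{l:thick}(b) gives
\[
 cdz^2\,\E|X|\le zsN+Czd\ln z\,\E|X| .
\]
Hence $\E|X|\le CsN/(dz)$. So $H(X)$ and the two expected numbers above are at most $CsN(\ln z)/z$.

Call $x\in I$ \emph{exceptional} if it is a defect, if $w_x\ne v_x$, or if more than $\delta^2z$ of its neighbors have $w\ne v$. Exceptional sites have density $o(s)$. At all other sites of $I$,
\begin{equation}\label{eq:eq}
 |w_x-\pi_x|\le\delta,\qquad |w_x-T((Dw)_x)|\le C_0\delta .
\end{equation}
Outside $I$ we have $w_x=T((Dw)_x)$ exactly.

Let $r_x$ be the distance from $w_x$ to the nearest well. It is either zero or larger than $\delta$. Define the wall energy
\begin{equation}
 \cE=\E\big[W(w_x)+\tfrac{b_c}4|w_x-w_y|^2\big].
\end{equation}

\begin{lemma}\label{l:l1}
$\E r_x\le C_0\cE$ and $s\le C\cE$.
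\end{lemma}
\begin{proof}
Put $\cE_x=W(w_x)+z^{-1}\sum_y|w_x-w_y|^2$, summed over the neighbors of $x$. We claim that for nonexceptional $x$,
\begin{equation}\label{eq:sub}
 (r_x-\delta)_++\tfrac12(1-\theta)\delta\,\ind[r_x>0]\le\theta\big(D(r-\delta)_+\big)_x+C_0\cE_x .
\end{equation}
For $C_0$ large, this is trivial unless $r_x>0$ and both $w_x$ and $(Dw)_x$ are within $\zeta/4$ of the same well $m_k$. In that case $|(D\pi)_x-m_k|\le\zeta$. Each neighbor $y$ with $w_y=v_y$ satisfies
\[
 |\pi_y-m_k|\le\max(r_y,\delta)+\delta^2+C_0|w_x-w_y|^2 .
\]
Indeed, either $|w_x-w_y|>\zeta/2$, or $m_k$ is the well nearest to $w_y$. Equation~(\ref{eq:contr}) now gives $r_x\le\theta\delta+\theta(D(r-\delta)_+)_x+C_0\cE_x+5\delta^2$, which implies Eq.~(\ref{eq:sub}) for small $\delta$.

Averaging over $x$ yields $\E r_x\le C_0\cE+o(s)$. A broken bond either has an end with $r>\delta$ or joins two different wells, so $s\le2\E r_x/\delta+C_0\cE$. The two claims follow by absorbing the term $o(s)$.
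\end{proof}

Next we coarse-grain $w$. Move the origin to a uniformly random site. List the binary digits of the coordinates in the following order: the lowest digit of $x_1$, \ldots, the lowest digit of $x_d$, the second digit of $x_1$, and so on. Let $w^{(j)}_x$ be the value of $w$ at the site obtained from $x$ by setting the first $j$ digits to zero. This field is constant on boxes of $2^j$ sites, and it is constant on $\Lambda$ for $j=\log_2N$.

The sites defining $w_x^{(j)}$ and $w_x^{(j+1)}$ are joined by at most $2^{j/d}$ unit edges, so
\begin{equation}\label{eq:dist}
 \Pb\big(w^{(j)}_x\ne w^{(j+1)}_x\big)\le C2^{j/d}s .
\end{equation}
To recover $w^{(j)}$ from $w^{(j+1)}$, name one site of $I$ in each box of size $2^{j+1}$ where they differ, and mark it with the new value. The expected number of such boxes is at most $C2^{-2j/3}sN$. Applying Lemma~\ref{l:code} on all levels from $j$ upwards gives
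\begin{equation}\label{eq:Hj}
 H(w^{(j)})\le Cd(j+\ln z)2^{-2j/3}sN+C\ln^2N .
\end{equation}
Take $j_0=\lceil30\log_2(d\ln z)\rceil$. In both cases (I) and (II),
\begin{equation}\label{eq:j0}
 \Pb\big(w_x\ne w_x^{(j_0)}\big)\le C(\ln z)^{11}s,\qquad H(w^{(j_0)})\le C(\ln z)^{-19}sN .
\end{equation}

Let $\xi$ be as in Lemma~\ref{l:mf}. Let $\cL$ consist of $w^{(j_0)}$ and the values of $w$ at the sites with $\xi_x=1$ and $w_x\ne w_x^{(j_0)}$. These sites lie in boxes of $2^{j_0}$ sites that meet $I$. Hence they lie in a set determined by $X$, of expected size at most $z^CsN$. Given $X$, they and their values have entropy at most $Cz^{-1/2}(\ln z)^{12}sN$. Altogether,
\begin{equation}\label{eq:HL}
 H(\cL)\le C(\ln z)^{-19}sN .
\end{equation}
The data $\cL$ determine
\begin{equation}
 \hat w=Dw^{(j_0)}+z^{1/2}D\big(\xi(w-w^{(j_0)})\big),\qquad\rho=T(\Pi\hat w).
\end{equation}
By Eq.~(\ref{eq:j0}), $\E|\hat w_x-(Dw)_x|^2\le Cz^{-1/2}(\ln z)^{11}s$. We add the sites with $|\hat w_x-(Dw)_x|>\delta$ to the exceptional sites, whose density remains $o(s)$. By Eq.~(\ref{eq:eq}), every other site satisfies
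\begin{equation}\label{eq:rho}
 |\rho_x-w_x|\le C_0\delta,\qquad\text{and}\qquad|\rho_x-\pi_x|\le C_0\delta\ \text{ if }x\in I .
\end{equation}
Because of the random origin, the joint law of $(K,\sigma,w,\rho)$ is translation invariant.

\section{Contour analysis: patching and results}
\label{sec:a}

\subsection{Patching of independent samples}

Let $A_k=\{x:|\rho_x-m_k|\le\sqrt\delta\}$, and let $B$ be the complement of their union. A bond is \emph{active} unless both ends lie in the same $A_k$. We denote this event by $\cA$. By Eq.~(\ref{eq:rho}), an active bond with nonexceptional ends is broken for $w$. So bonds of any direction are active with probability at most $C_0s$.

Fix $k$, and write $A=A_k$, $a=\Pb(x\in A)$ and $\bar m=\E[\sigma_x|x\in A]$. Equations~(\ref{eq:half}), (\ref{eq:small}), (\ref{eq:rho}) and (\ref{eq:site}) give
\begin{equation}\label{eq:typ}
 a\ge\frac1{3q},\qquad\E\big[|\pi_x-m_k|;x\in A\big]=o(1),\qquad\bar m=m_k+o(1).
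\end{equation}

Take $\nu+1$ independent copies of the whole system, including couplings and auxiliary variables, where $\nu=\lceil\ln z\rceil$. In the last copy replace $A$ by $\Lambda$. Give each site the spin $\sigma'_x$ of the first copy in which it belongs to $A$. Give each bond the coupling $K'_{xy}$ of the first copy in which it touches $A$.

The couplings $K'$ are not independent, because the domains have adapted to the disorder. The next lemma bounds the resulting gain. It is the Imry--Ma estimate, and it requires $d\ge3$.

\begin{lemma}\label{l:im}
$N^{-1}\E\ln Z(K')\le f_L+o(s)$.
\end{lemma}
\begin{proof}
For a map $\iota$ from the bonds to the copies, let $K^\iota$ take each coupling from the indicated copy. Let $\iota,\iota'$ be deterministic maps that differ on a fraction $\Delta$ of the bonds, and put $F=\ln Z(K^\iota)-\ln Z(K^{\iota'})$. Given the shared couplings, the two terms are independent and identically distributed. Each is a function of $zN\Delta/2$ independent couplings, with Lipschitz constant one in each. The associated martingale increments are bounded by $2b$ and have conditional variance at most $[K^2]\le C/z$. Hence $\E e^{\lambda F}\le e^{C\lambda^2N\Delta}$ for $0<\lambda\le1$. For random maps, Lemma~\ref{l:ent} then gives
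\begin{equation}\label{eq:chain}
 \E F\le C\Big(\sqrt{N\,\E\Delta\;H(\iota,\iota')}+H(\iota,\iota')\Big).
\end{equation}

Let $\iota$ be the map defining $K'$. Let $\iota^{(j)}$ be the map obtained when $A$ is replaced by $\{w^{(j)}=m_k\}$ in the first $\nu$ copies. We pass from $\iota$ to $\iota^{(j_0)}$, then through all higher levels to a constant map, and finally to the constant map $1$. For the last map the mean of $\ln Z$ is $Nf_L$.

In the first step, Eqs.~(\ref{eq:j0})--(\ref{eq:rho}) give $\E\Delta\le C\nu(\ln z)^{11}s$ and entropy at most $C\nu(\ln z)^{-19}sN$. In step $j$, the two quantities are bounded by $2\nu$ times Eq.~(\ref{eq:dist}) and $\nu$ times Eq.~(\ref{eq:Hj}). The last step has entropy at most $\ln(\nu+1)$. The sum of the bounds~(\ref{eq:chain}), divided by $N$, is at most
\[
 C\nu\Big((\ln z)^{-4}s+s\sum_{j\ge j_0}d(j+\ln z)2^{-j/6}+N^{-1/2}\ln^2N\Big)=o(s).\qedhere
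\]
\end{proof}

We now use $\sigma'$ as a trial state for $K'$. Let $\cG$ denote the couplings, the auxiliary variables and $\cL$ of one copy. Put $h_k=N^{-1}H(\sigma_A|\cG)$ and $G(a)=\sum_{i=0}^{\nu-1}(1-a)^i$. Given the data $\cG$ of all copies, $K'$ is fixed and the spins of different copies are independent.

\emph{Entropy.} Order the sites. At a given value of $\cG$, assign to each $x\in A$ the entropy of $\sigma_x$ given the earlier spins in $A$. The sum of these numbers has mean $Nh_k$. The entropy of any subset of the spins in $A$ is at least the sum over that subset, because dropping conditions increases entropy. A site of $A$ in copy $i$ is used with probability $(1-a)^{i-1}$, independently of that copy. The conditional entropy of $\sigma'$ per site is therefore at least
\begin{equation}\label{eq:pent}
 G(a)h_k+(1-a)^\nu N^{-1}H(\sigma|K).
\end{equation}

\emph{Energy.} Let $\kappa_e=\Pb(x\in A,\,x+e\notin A)\le C_0s$. A bond in direction $e$ touches $A$ with probability $a+\kappa_e$. Put $\tau=\sigma$ on $A$ and $\tau=\bar m$ off $A$. Let $\Psi=\frac z2K_{xy}\tau_x\cdot\tau_y$ if the bond touches $A$, and $\Psi=0$ otherwise.

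Suppose a bond first touches $A$ in copy $i\le\nu$, with only one end. The other spin then comes from a later, independent copy, and its mean is $\bar m+O((1-a)^{\nu-i})$. These corrections to $\bar m$ have total weight at most $C\nu(1-a)^{\nu-1}=o(1)$, and they concern only bonds leaving $A$. By Lemma~\ref{l:loc} they contribute $o(s)$. With $e=y-x$, we obtain
\begin{equation}\label{eq:pen}
 \tfrac z2\E K'_{xy}\sigma'_x\cdot\sigma'_y=\E\big[G(a+\kappa_e)\Psi\big]+\tfrac z2\E\big[(1-a-\kappa_e)^\nu K_{xy}\sigma_x\cdot\sigma_y\big]+o(s).
\end{equation}
Uniformly in $e$,
\[
 G(a+\kappa_e)=G(a)(1-\kappa_e/a)+o(s),\qquad(1-a-\kappa_e)^\nu=(1-a)^\nu+o(s).
\]
By Lemma~\ref{l:loc} these errors contribute $o(s)$, whatever the signs of the couplings. The same lemma, with the constant field $m_k$ in place of $\rho$, combines with Eq.~(\ref{eq:typ}) to give
\[
 \E[\kappa_e\Psi]=a\tfrac b2|m_k|^2\,\E\kappa_e+o(s).
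\]

By the Gibbs variational principle, the sum of Eqs.~(\ref{eq:pent}) and (\ref{eq:pen}) is at most $N^{-1}\E\ln Z(K')$. We use Lemma~\ref{l:im}, Eq.~(\ref{eq:id}) and $1-(1-a)^\nu=aG(a)$, and divide by $G(a)\ge1$. Restoring the index $k$, the result is
\begin{align}
 \Pb(x\in A_k)f_L\ge{}&h_k+\tfrac z2\E\big[K_{xy}\sigma_x\cdot\sigma_y;\,x,y\in A_k\big]\nonumber\\
 &+\E\big[zK_{xy}\sigma_x\cdot\bar m_k-\tfrac b2|m_k|^2;\,x\in A_k,\ y\notin A_k\big]-o(s).\label{eq:patch}
\end{align}

\subsection{Comparison of free energies}
\label{sec:cmp}

By subadditivity of entropy,
\[
 N^{-1}H(\sigma|K)\le N^{-1}H(\cL)+\sum_kh_k-\E[\sigma_x\cdot\ln\rho_x;\,x\in B].
\]
Insert this into Eq.~(\ref{eq:id}) and subtract the sum of Eq.~(\ref{eq:patch}) over $k$. All bulk terms cancel exactly, leaving
\begin{align}
 \Pb(x\in B)f_L\le{}&-\E[\sigma_x\cdot\ln\rho_x;\,x\in B]+\tfrac z2\E[K_{xy}\sigma_x\cdot\sigma_y;\cA]\nonumber\\
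 &-\sum_k\E\big[zK_{xy}\sigma_x\cdot\bar m_k-\tfrac b2|m_k|^2;\,x\in A_k,\ y\notin A_k\big]+o(s).\label{eq:left}
\end{align}

Every remaining term involves only active bonds and their ends. Apart from a set of such bonds of density $o(s)$, Eq.~(\ref{eq:rho}) gives $|\pi-\rho|\le C_0\delta$ at both ends. By Lemma~\ref{l:loc} and Eq.~(\ref{eq:HL}), we may therefore replace $\sigma$ by $\rho$ and $zK$ by $b$ at a cost $C_0\delta\,\Pb(\cA)+o(s)$. Replacing $\bar m_k$ by $m_k$, $b$ by $b_c$ and $f_L$ by $\phi^*(b_c)$ costs $o(s)$. Now use
\[
 \E[\rho_x\cdot\rho_y;\cA]=\E[|\rho_x|^2;\,x\in B]+\sum_k\E[|\rho_x|^2;\,x\in A_k,\ y\notin A_k]-\tfrac12\E[|\rho_x-\rho_y|^2;\cA].
\]
Equation~(\ref{eq:left}) becomes
\begin{align}
 \E[W(\rho_x);\,x\in B]+\tfrac{b_c}4\E[|\rho_x-\rho_y|^2;\cA]
 &\le\tfrac{b_c}2\sum_k\E[|\rho_x-m_k|^2;\,x\in A_k,\ y\notin A_k]+C_0\delta\,\Pb(\cA)+o(s)\nonumber\\
 &\le C_0\delta\,\Pb(\cA)+o(s).\label{eq:fin}
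\end{align}

A nonexceptional site of $B$ has $r_x\ge\sqrt\delta/2$. Nonexceptional neighbors in different sets $A_k$ have $|w_x-w_y|\ge\zeta$. Lemma~\ref{l:l1} thus gives $\Pb(\cA)\le C_0\cE/\sqrt\delta$, and it shows that $o(s)=o(\cE)$. The right side of Eq.~(\ref{eq:fin}) is at most $C_0\sqrt\delta\,\cE$.

On the left side we may replace $\rho$ by $w$ with an error of the same size. We then obtain $\cE$, except for the contributions of sites outside $B$ and of inactive bonds. At nonexceptional sites outside $B$ we have $r_x\le2\sqrt\delta$. These contributions are therefore at most
\[
 C_0\E[r_x^2;\,r_x\le2\sqrt\delta]+o(s)\le C_0\sqrt\delta\,\cE .
\]
Hence $\cE\le C_0\sqrt\delta\,\cE$, with $C_0$ independent of $\delta$. Since $\cE\ge s/C>0$, this is impossible for small $\delta$. The proposition is proved.

\subsection{Latent heat and phase diagram}

Take $n=L/4$. By the proposition and Eq.~(\ref{eq:mis}), $w^{[n]}$ agrees with $v$ except on a set of density $o(1)$. Any two sites are joined by at most $dL$ unit edges. So their values of $w^{[n]}$ differ with probability at most $C_0dLs_n$, which vanishes as $L\to\infty$. Together with Eq.~(\ref{eq:half}), this gives a random index $k_*$, common to the whole torus, such that
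\begin{equation}\label{eq:coex}
 \E|u_x-m_{k_*}|=o(1),\qquad\Pb(k_*=0)=\tfrac12+o(1),\qquad\Pb(k_*=k)=\tfrac1{2q}+o(1)\quad(k\ge1).
\end{equation}
Since $\sum_x\sigma_x=\sum_xu_x$, part (b) of the theorem follows.

Let $\mathsf e=(bN)^{-1}\sum_{\langle xy\rangle}K_{xy}\sigma_x\cdot\sigma_y$. Apply Eq.~(\ref{eq:av}) with $c_{xy}=\pm\sigma_x\cdot\sigma_y$, and Lemma~\ref{l:ent} with $\cL$ the sign of the deviation. This shows that $\mathsf e$ differs from $(2N)^{-1}\sum_x\sigma_x\cdot u_x$ by $o(1)$ in mean. By Eq.~(\ref{eq:coex}),
\begin{equation}\label{eq:two}
 \E\big|\mathsf e-\tfrac12|m_{k_*}|^2\big|=o(1).
\end{equation}

Let $b_t=b_c+o(1)$ be a limit point of $b_L$. For $h>0$, the Gibbs probability of $\mathsf e\ge t$ is at most $e^{-Nht}Z(b_L+h)/Z(b_L)$. If $t>f'(b_t+)$ and $h$ is small, this tends to zero in probability along the subsequence. In the same way, values of $\mathsf e$ below any $t<f'(b_t-)$ are excluded. Equation~(\ref{eq:two}) therefore forces
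\[
 f'(b_t+)\ge\tfrac12|m_1|^2-o(1),\qquad f'(b_t-)\le\tfrac12|m_0|^2+o(1).
\]
The opposite inequalities follow from convexity and $f=\phi^*+o(1)$, since the one-sided derivatives of $\phi^*$ at $b_c$ are $\frac12|m_0|^2$ and $\frac12|m_1|^2$. Finally,
\[
 |m_0|^2=\frac1q,\qquad|m_1|^2-|m_0|^2=\frac{(q-2)^2}{q(q-1)} .
\]
This completes the proof of the theorem.

For bond dilution, the hypotheses reduce to $z(1-p)\ge C$, which is Eq.~(\ref{eq:main}) in case (I). The transition temperature and the latent heat per site are
\begin{equation}
 k_BT_c=\frac{(q-2)\,z(1-p)J_0}{2(q-1)\ln(q-1)}\,(1+o(1)),\qquad
 \Delta E=\frac{(q-2)^2}{2q(q-1)}\,z(1-p)J_0\,(1+o(1)).
\end{equation}
The errors vanish as $z(1-p)\to\infty$, however large $z$ itself is. For the 4-state model the leading values are $z(1-p)J_0/(3\ln3)$ and $z(1-p)J_0/6$.

For $z(1-p)<1$ all clusters of present bonds are finite, by comparison with a branching process. Then $f$ is an average of free energies per site of finite clusters, whose derivatives are uniformly bounded, so $f$ is differentiable. The smallest mean coordination number above which the transition is always first order thus lies between $1$ and a constant.

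The theorem also applies to the $\pm J$ model with a fraction $p<1/2$ of antiferromagnetic bonds, where $1/\eps=z(1-2p)^2$. A latent heat persists up to $p=\frac12-C/\sqrt z$.

\section{Conclusions}

We have shown that quenched bond dilution cannot soften the first-order transition of the $q\ge3$ Potts model as long as the mean number of bonds per site exceeds a constant. On the hypercubic lattice, any tricritical point at which this first-order line ends must satisfy $1-p\le C(q)/(2d)$. In three dimensions the corresponding bound holds uniformly in the range of the bonds. The softening that Refs.~\cite{hj,chat} observe at moderate dilution is therefore possible only on lattices of limited coordination number.

Our constants have not been evaluated. We prove nothing about the nearest-neighbor model in $d=3$, and we do not decide whether a tricritical point exists between the percolation threshold and the region~(\ref{eq:main}). There the spins are strongly correlated with the individual bonds, and Lemma~\ref{l:av} would have to be replaced by a description of Bethe type.

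\end{document}
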